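\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\tw}{\operatorname{tw}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{Positive Braid Links Are Legendrian Simple}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subject of this paper is the Legendrian classification of closed positive braids in tight contact 3-manifolds. We show that such a link has exactly one non-destabilizable Legendrian representative, so that its representatives are classified by the invariants $tb$ and $r$ of their components (Theorem~\ref{thm:braids}). In particular, two positive braids with smoothly isotopic closures have Legendrian isotopic closures. The proof, given in Sections~\ref{sec:manip} and~\ref{sec:main}, applies equally to a positive braid drawn along an arbitrary null-homologous knot with a sufficiently positive framing (Theorem~\ref{thm:main}). Section~\ref{sec:class} derives the classification results.

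The simplest closed positive braid is the unknot, whose Legendrian representatives were classified by Y.~Eliashberg and M.~Fraser \cite{EF}. Their theorem is used below. J.~Etnyre and K.~Honda treated torus knots \cite{EH1}, and torus links were classified in \cite{DG,DET}. For sufficiently positive cables, A.~Chakraborty, J.~Etnyre and H.~Min reduced the problem to the companion \cite{CEM}, and J.~Etnyre and V.~V\'ertesi studied satellites of uniformly thick knots \cite{EVe}. R.~Casals observed that an algebraic link has a unique representative with maximal $tb$ \cite{Ca}; for families of such links see \cite{FM}. The transversal representative of a positive braid knot with maximal self-linking number is unique by work of J.~Etnyre and J.~Van Horn-Morris \cite{EVH}. I.~Dynnikov and M.~Prasolov gave an algorithm which compares any two given Legendrian knots \cite{DP}.

These classifications rely on a torus adapted to the link, or cover only maximal representatives. A typical positive braid knot is hyperbolic, and as far as we know even the uniqueness of its maximal Legendrian representative was not established. This uniqueness matters for the cluster theory of positive braids \cite{FPST,GSW}, where one attaches objects to a braid and asks whether they depend only on the link. Our hypotheses cannot simply be dropped: the positive knot $5_2$ is not Legendrian simple \cite{Ch}, and neither is a certain positive cable of the trefoil \cite{EH2}.

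Several tools are borrowed. Crossing arcs and twisted faces of a diagram go back to W.~Menasco \cite{Me}. Maximizing the twisting of auxiliary Legendrian curves and then inspecting convex surfaces between them is the method of \cite{Ho,EH1,CGH}. That curves carried by a suitable branched surface are positive braids is an idea of J.~Birman and R.~Williams \cite{BW}. The new step is Proposition~\ref{prop:key}: if the faces of the diagram contain no bypass, then they carry a Legendrian positive braid which violates the Bennequin inequality.

\medskip
\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection{Legendrian links}

Throughout, $(M,\xi)$ is a connected, co-oriented, tight contact 3-manifold, oriented by $\xi$. Links are oriented. Twisting is measured in full turns, and right-handed turns count positively.

The stabilization $S_\pm$ of a component lowers $tb$ by $1$ and changes $r$ by $\pm1$. Stabilizations are well defined up to Legendrian isotopy and commute. We call $L$ a {\it stabilization} of $L'$ if it is obtained from $L'$ by finitely many of these operations, possibly none. If at least one is used, $L$ is {\it destabilizable}.

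\begin{Thm}[\cite{Be,El}]\label{thm:ben}
A Legendrian knot $\gamma\subset M$ with a Seifert surface $\Sigma$ satisfies $tb(\gamma)\le-\chi(\Sigma)$.
\end{Thm}

\begin{Thm}[\cite{EF}]\label{thm:EF}
There is a unique topologically trivial Legendrian knot $U\subset M$ with $tb=-1$, up to Legendrian isotopy. Every topologically trivial Legendrian knot in $M$ is a stabilization of $U$.
\end{Thm}

\subsection{Convex surfaces}\label{sec:convex}

We use the following facts from \cite{Gi,Ho}. A Legendrian graph has a ribbon tangent to $\xi$ along the graph. It also has a standard neighborhood $N$ with convex boundary, whose dividing set is the boundary of the ribbon. Let $F$ be a disk outside $N$ whose boundary is a Legendrian curve on $\p N$, meeting this dividing set in $2p>0$ {\it marked points}.

\begin{description}
\item[(C1)] After a perturbation $F$ is convex. Since $\xi$ is tight, its dividing set consists of $p$ arcs, whose ends alternate with the marked points. The components of the complement of these arcs are the {\it regions} of $F$.

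\item[(C2)] (Flexibility and Legendrian realization.) The dividing set determines the contact structure near $F$, up to an isotopy of $F$ relative to its boundary. Suppose that in some regions we choose one arc joining two marked points. These arcs can be made Legendrian without changing the dividing set, and they have twisting $0$ relative to $F$.

\item[(C3)] Suppose that $p>1$ and that a region contains just one marked point. A Legendrian arc joining the two neighboring marked points cuts off a half-disk, called a {\it bypass}. Its base has twisting $-1$. If the base lies on a Legendrian link which otherwise misses the bypass, then that link is destabilizable \cite{EH1}.

\item[(C4)] A tight solid torus whose convex boundary has two longitudinal dividing curves is a standard neighborhood of a Legendrian core. This core maximizes the twisting among Legendrian cores. If one such solid torus lies concentrically in another, and their dividing curves have the same slope, then the layer between them is contactomorphic to an invariant collar of a convex torus.
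\end{description}

\subsection{Legendrian closures and satellites}\label{sec:sat}

Fix a positive braid $\beta$ with $n\ge2$ strands and $w$ crossings, in which every generator occurs. This is the case when the closure of $\beta$ is non-split. Let $W=(\R/\Z)\times\R^2$, with positively oriented coordinates $(t,u,v)$. We call $\p_v$ {\it vertical}.

Draw the closed diagram of $\beta$ in the $(t,u)$-annulus. The strands run along the lines $u=1,\dots,n$ except near the crossings. The crossings occur one at a time for $0<t<\frac12$, and near each of them the two strands are straight with slopes $\pm1$. Lift the diagram to a link $K\subset W$ by setting $v=-du/dt$. At a crossing the descending strand lies at $v=1$ and the ascending strand at $v=-1$, so the crossing is positive.

Let $J\subset M$ be a null-homologous knot of genus $g$, and let $m_0$ be an integer with
\begin{equation}\label{eq:framing}
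m_0\ge 2g .
\end{equation}
Embed $W$ in $M$, preserving orientation, as a tubular neighborhood of $J$ in which $\p_v$ defines the framing $m_0$. All embeddings $f:W\to M$ below belong to this isotopy class. The link type of $f(K)$ is denoted by $J(\beta,m_0)$. If $J$ is the unknot and $m_0=0$, it is the ordinary closure of $\beta$.

For $k\ge1$ let $W_k$ denote $W$ with the contact form
\begin{equation}\label{eq:model}
\alpha=\cos\chi\,du-\sin\chi\,dv+hv\,dt .
\end{equation}
Here $\chi(t)=0$ and $h(t)=1$ on $[0,\frac12]$. On $(\frac12,1)$ the function $\chi$ increases from $0$ to $2\pi k$ with $\chi'>0$, while $h\ge0$ vanishes wherever $\cos\chi\le\frac12$. Then $\alpha\wedge d\alpha=(\chi'+h\cos\chi)\,dt\wedge du\wedge dv$ is positive. The link $K$ and the circle $C_0=\{u=v=0\}$ are Legendrian, and $C_0$ has twisting $-k$ relative to $\p_v$. The dilations of the $(u,v)$-plane are contactomorphisms, and the tubes $u^2+v^2\le R^2$ are standard neighborhoods of $C_0$.

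Let $C$ be a Legendrian representative of $J$. Then $k=m_0-tb(C)$ is positive by Theorem~\ref{thm:ben}. Identify neighborhoods of $C_0\subset W_k$ and of $C$ by a contactomorphism preserving their orientations and the co-orientation. We denote the image of a small dilate of $K$ by $\Lambda(C,\beta)$. The framing $m_0$ is fixed and omitted from the notation.

This is the usual Legendrian satellite \cite{EVe}. Indeed, in the coordinates
$$z=u\cos\chi-v\sin\chi,\qquad y=-\chi'(u\sin\chi+v\cos\chi)-hv$$
we have $\alpha=dz-y\,dt$. The front of $K$ is then the diagram of $\beta\Delta^{2k}$, where $\Delta$ is the positive half twist. It follows that
\begin{equation}\label{eq:invts}
tb(\Lambda(C,\beta))=n\,tb(C)+n(n-1)m_0+w,\qquad r(\Lambda(C,\beta))=n\,r(C).
\end{equation}
For $C=U$ and $m_0=0$ we write $\Lambda(\beta)$. This is the {\it Legendrian closure} of $\beta$, and it has $tb=w-n$.

\begin{Lem}\label{lem:stab}
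The link $\Lambda(S_\pm C,\beta)$ is obtained from $\Lambda(C,\beta)$ by applying $S_\pm$ once on each of the $n$ strands.
\end{Lem}

\begin{proof}
Draw $S_\pm C$ locally as a front with a zigzag. The satellite consists of $n$ vertical translates of this front, with $\beta\Delta^{2k+2}$ inserted. Slide one half twist $\Delta$ to each of the two cusps of the zigzag. A half twist next to $n$ translates of a cusp cancels their crossings and leaves $n$ nested cusps. (This is the standard isotopy between the two fronts of $\Lambda(\beta)$, see \cite{CN}.) We obtain $n$ disjoint parallel zigzags, which can be slid apart along their strands. The rest of the picture is $\Lambda(C,\beta)$.
\end{proof}

\subsection{Main Theorem}

\begin{Thm}\label{thm:main}
Under the assumption \eqref{eq:framing}, every Legendrian link of type $J(\beta,m_0)$ in a tight contact $3$-manifold is a stabilization of $\Lambda(C,\beta)$, for some non-destabilizable Legendrian representative $C$ of $J$.
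\end{Thm}

The proof respects components: if the link is given as $f(K)$, its components correspond to those of $\Lambda(C,\beta)$ through $K$. For the unknot this yields the following classification.

\begin{Thm}\label{thm:braids}
Let $L$ and $L'$ be Legendrian links in a tight contact $3$-manifold, smoothly isotopic to the closure in a ball of a positive braid $\beta$ as above. Then both are stabilizations of $\Lambda(\beta)$. If a smooth isotopy from $L$ to $L'$ matches components with equal $tb$ and equal $r$, then there is a Legendrian isotopy from $L$ to $L'$ matching the components in the same way.
\end{Thm}

\subsection{The twisting of a positive braid}

The assumption \eqref{eq:framing} enters through one estimate. Let $\gamma\subset W$ be a knot which is Legendrian for $f^*\xi$. After a smooth isotopy to a closed braid diagram, denote by $\tw(\gamma)$ the twisting of its contact framing relative to $\p_v$.

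\begin{Lem}\label{lem:twist}
If all crossings of the diagram are positive, then $\tw(\gamma)<0$.
\end{Lem}

\begin{proof}
Let the diagram have $m$ strands and $q$ crossings. Then
$$tb(f(\gamma))=q+m^2m_0+\tw(\gamma).$$
In the Seifert framing of $J$, the knot is a positive braid with $q+m(m-1)m_0$ crossings. Take $m$ parallel minimal Seifert surfaces of $J$ and add one band for each crossing. The resulting surface has $-\chi=m(2g-1)+q+m(m-1)m_0$. By Theorem~\ref{thm:ben},
$$\tw(\gamma)\le -m(m_0-2g+1)<0 .\qedhere$$
\end{proof}

\section{Manipulation of the skeleton}\label{sec:manip}

In this section we fix a Legendrian link $L$ of type $J(\beta,m_0)$ and consider embeddings $f$ with $f(K)=L$. We work in $W$ and write $\xi$ for $f^*\xi$.

\subsection{Crossing arcs and bricks}\label{sec:bricks}

At each crossing join the two strands by the vertical segment $-1\le v\le1$. We use one letter $c$ for the crossing and for this {\it crossing arc}, and call the ends of the arc its {\it feet}. The {\it skeleton} $G$ is the union of $K$ and the crossing arcs. The feet cut $K$ into {\it edges}. Each crossing has two incoming and two outgoing edges.

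The crossings between the lines $u=i$ and $u=i+1$ form a {\it column}. Between two consecutive crossings of a column (which coincide if the column has only one) lies a face of the diagram. It lifts to a disk bounded by edges and crossing arcs, which we call a {\it brick}. Away from the crossings the bricks lie in the surface $v=0$.

A crossing arc $c$ is adjacent to a {\it left} and a {\it right} brick in its own column, and to one {\it side} brick in each neighboring column. Along $c$, except very near the feet, these bricks are the vertical half-planes in the directions $-\p_t$, $\p_t$ and $\pm\p_u$. As we move away from $c$, each of them makes a quarter turn and becomes horizontal, its upper part tilting towards the overpassing strand. In the right brick the vertical direction tilts towards $-\p_u$ as $t$ increases. In the side brick with direction $\p_u$ it tilts towards $-\p_t$ as $u$ increases. The other two bricks are obtained from these by a rotation through $\pi$ about $c$. Therefore
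\begin{equation}\label{eq:quarter}
\begin{array}{l}
\text{the turn equals $+\frac14$ for the left and right bricks,}\\
\text{and $-\frac14$ for the side bricks.}
\end{array}
\end{equation}

\subsection{Standard form}

We say that $f$ is in {\it standard form} if $G$ is Legendrian and there are integers $D_c\ge0$ and $k_e\ge0$ with the following properties.

\begin{enumerate}
\item Near a crossing arc $c$ we have
$$\xi=\ker(\sin\psi\,dt-\cos\psi\,du),$$
where $\psi=\psi(v)$ satisfies $\psi'<0$, $\psi(-1)=\frac\pi4$ and $\psi(1)=-\frac\pi4-\pi D_c$.

\item Along an edge $e$ the plane $\xi$ contains $\p_v$, except on one short horizontal piece. This piece lies after the initial crossing of $e$ and before the next crossing of the diagram. Along it $\xi=\ker(\cos\chi\,du-\sin\chi\,dv)$, where $\chi(t)$ increases from $0$ to $\pi k_e$. Near the points where $\chi\equiv\frac\pi2\pmod\pi$ this formula holds in a neighborhood of $e$.
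\end{enumerate}

Thus $e$ has twisting $-k_e/2$ relative to $\p_v$. The right brick of $c$ is tangent to $\xi$ at both feet, and $c$ has twisting $-D_c/2$ relative to it.

Conversely, suppose that $G$ is Legendrian and that $\xi$ has the above form near the feet. These twistings then define integers $D_c$ and $k_e$. If none of them is negative, the neighborhood theorem for Legendrian arcs brings $f$ to standard form by an isotopy preserving the image of $G$.

We use $\psi$ as a height coordinate along $c$, keeping in mind that it decreases upwards. Consider a curve in the $(t,u)$-plane near the crossing, and let $\vartheta$ be the angle from $\p_t$ to its velocity. By (1),
\begin{equation}\label{eq:lift}
\text{its lift to the height $\psi=\vartheta-j\pi$, $j\in\Z$, is Legendrian,}
\end{equation}
provided that this height is attained. The contact framing of the lift is vertical.

\begin{Lem}\label{lem:exist}
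The embedding $f$ can be put in standard form.
\end{Lem}

\begin{proof}
Each component of $K$ is a closed positive braid, so it has negative twisting by Lemma~\ref{lem:twist}. We can therefore isotope $f$, keeping $f(K)=L$, so that $\xi$ has the required form near $K$, with all the twisting of a component placed on one of its edges. The crossing arcs are now Legendrian near their feet. Approximate them by Legendrian arcs relative to the feet, and stabilize these until all $D_c\ge0$.
\end{proof}

\subsection{Rays and regions}\label{sec:rays}

Let $f$ be in standard form and let $N$ be a thin standard neighborhood of $G$. By Legendrian realization we take the curves in which the bricks meet $\p N$ to be Legendrian. They run along the sides of the tubes around the edges, and vertically along the cylinders around the crossing arcs.

The ribbon of $G$ is vertical along the edges, except on the pieces where $\xi$ twists. Along a crossing arc it points in the direction $\psi(v)$. Hence the marked points of a brick are the ends of the following horizontal Legendrian segments, along which the brick is tangent to $\xi$. We call these segments {\it rays}.

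\begin{itemize}
\item The left and right bricks of $c$ each have $D_c+1$ {\it main rays} issuing from $c$. They lie at the heights $\psi=-j\pi$, $0\le j\le D_c$. We call $j$ the {\it level}.
\item Each side brick of $c$ has $D_c$ {\it side rays}, at the heights $\psi=-\frac\pi2-j\pi$, $0\le j<D_c$.
\item Each brick adjacent to an edge $e$ has $k_e$ {\it edge rays} issuing from $e$, at the points where $\chi\equiv\frac\pi2\pmod\pi$.
\end{itemize}

Every brick has at least two rays. Make the bricks convex as in (C1). A ray is {\it lone} if it is the only ray in its region.

The {\it initial rays} of a crossing $c$ are the following rays of its right brick: the main rays issuing from $c$, and the edge rays on the two outgoing edges of $c$. They follow one another along the boundary of the brick. We call the first and the last of them {\it outer}, and the others {\it inner}. Thus an outer ray is either the last ray of an outgoing edge, or the main ray nearest to the foot of an outgoing edge $e$ with $k_e=0$.

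\subsection{Modifications at a lone ray}

\begin{Lem}\label{lem:moves}
Let $x$ be an inner initial ray of $c$ which is lone.
\begin{enumerate}
\item[a)] If $x$ is an edge ray, then $L$ is destabilizable.
\item[b)] If $x$ is a main ray and $D_c>0$, then $L$ has a standard form in which $D_c$ is smaller and the numbers $D$ of the other crossings are unchanged.
\item[c)] If $x$ is a main ray and $D_c=0$, then $L$ has a standard form with the same numbers $D$, in which one half turn has moved from each outgoing edge of $c$ to the incoming edge of the same strand. Its convex bricks can be chosen as follows. The right brick of $c$ loses the dividing arc around $x$. The left brick gains a dividing arc around its new main ray at $c$. The dividing sets are otherwise unchanged.
\end{enumerate}
\end{Lem}

We call the modification in c) a {\it sweep} of $c$.

\begin{proof}
Let $F$ be the right brick of $c$. The two neighbors of $x$ are initial rays lying in one region. Join them by a Legendrian arc as in (C2), and extend it along these rays to an arc $a$ with ends on $G$. The arc $a$ has twisting $0$ relative to $F$ and cuts off a half-disk $T$ containing $x$.

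\smallskip
a) Since $x$ is inner, one neighbor is the next ray of the same edge. The other is either the preceding ray of this edge or the main ray nearest to its foot. In the second case, turning $T$ about $c$ through the angle $\pi/4$ moves that main ray to the foot. In both cases $T$ is a bypass with base on $L$, and (C3) applies.

\smallskip
b) If both neighbors are main rays, replace the part of $c$ between them by $a$ and round the corners. The new arc is isotopic to $c$ across $T$, and its twisting is larger by $1$. So $D_c$ drops by $2$.

Otherwise $x$ is the main ray nearest to one foot. Its neighbors are the next main ray and the first ray $y$ of the outgoing edge at this foot. Replace the end of $c$ by $a$, so that the foot moves along $L$ to $y$. Sliding across $T$ gives a smooth isotopy of the skeleton which preserves $L$. At the new foot, as at the old one, a Legendrian arc meets $L$ transversally and the brick spans one of the two angles between them. So we can make $f$ standard near this foot, with the closure of $F\setminus T$ as the right brick.

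We read off the new numbers from this brick. The new arc has twisting $-(D_c-1)/2$, and the outgoing edge has lost the ray $y$. The total twisting of the strand is unchanged, so its incoming edge has gained one half turn. No other number changes, and none becomes negative.

\smallskip
c) Here the neighbors of $x$ are the first rays of the two outgoing edges. Take $c'=a$ as the new crossing arc. Sliding $c$ across $T$ is a smooth isotopy supported in a small ball $Q$ around $T$. Applying the computation in b) at both feet gives $D_{c'}=0$ and the stated change of the numbers $k_e$.

It remains to compare the bricks. The disk $T$ is bounded by $c$, $c'$ and two segments of $L$, and has one dividing arc. Let $N'$ be a standard neighborhood of $G\cup c'$ with a contact 2-handle attached along $T$. Then $N'$ is obtained from $N$ by attaching the bypass $T$, which lies in the old right brick. The construction of $N'$ is symmetric in $c$ and $c'$. So $N'$ is also obtained from a standard neighborhood of the new skeleton by attaching a bypass. This second bypass lies in the new left brick and surrounds its main ray at $c'$.

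Remove the respective bypass from the old and from the new system of bricks. Both systems then have their boundaries on $\p N'$. They are smoothly isotopic, by an isotopy supported in $Q$. Inside $Q$, each boundary arc of either system crosses the dividing set of $\p N'$ exactly once. For a side brick the crossing is at an edge ray, and for the left and right bricks it is the one crossing that remains near the crossing arc.

These arcs are therefore in minimal position with respect to the dividing set. Hence the two arc systems are isotopic through arcs transversal to it. By flexibility on $\p N'$, the truncated old convex bricks can serve as the truncated new ones. Putting the second bypass back into the left brick gives the stated dividing sets.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{General scheme of proof}

We show that a non-destabilizable link $L$ is one of the satellites $\Lambda(C,\beta)$. There are four steps.

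\begin{enumerate}
\item Lemma~\ref{lem:moves} can always be applied (Proposition~\ref{prop:key}).
\item Consequently the crossings can be swept indefinitely. This forces all $D_c$ to vanish and determines the dividing sets (Proposition~\ref{prop:ladder}).
\item Further sweeps collect all the twisting in one place (Lemma~\ref{lem:collect}).
\item A neighborhood of the bricks is then a standard neighborhood of a Legendrian knot $C$, and $L=\Lambda(C,\beta)$ (Section~\ref{sec:end}).
\end{enumerate}

\subsection{Existence of a lone ray}

\begin{Prop}\label{prop:key}
For every standard form and every choice of convex bricks, some inner initial ray is lone.
\end{Prop}

\begin{proof}
Suppose not. We construct a Legendrian knot contradicting Lemma~\ref{lem:twist}.

No region contains two initial rays. Indeed, the regions of the initial rays between them would be confined to that boundary interval, and an innermost one would contain a single ray, which is inner. So each inner initial ray $x$ shares its region with a ray $x'$ which is not initial in that brick. Join $x$ to $x'$ by an arc in this region. There is at most one such arc per region, so by (C2) we can make all of them Legendrian.

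\smallskip
{\it The successor of a ray.} To each initial ray $x$ we assign a path leading to an initial ray $s(x)$ of a later crossing $c'$. If $x$ is inner, follow the arc to $x'$. There are three cases.

\begin{itemize}
\item The ray $x'$ is a main ray of level $j$ in the left brick of $c'$. Then $s(x)$ is the main ray of level $j$ in the right brick of $c'$.
\item The ray $x'$ is a side ray of $c'$. We arrive along it in the direction $\vartheta=\pm\frac\pi2$, and its height is $\psi=\vartheta-j\pi$ for a unique $j$ with $0\le j\le D_{c'}$. Then $s(x)$ is the main ray of level $j$ in the right brick of $c'$.
\item The ray $x'$ is an edge ray. As it is not initial, its edge is outgoing for a crossing $c'$ of a neighboring column. Then $s(x)$ is the opposite ray on the other side of this edge. It lies in the right brick of $c'$.
\end{itemize}

If $x$ is outer, follow $K$ instead. If $x$ is the last ray of an edge, start at the base of $x$. If $x$ is a main ray, start at the adjacent foot and take an outgoing edge without rays. In either case go on to the end of the edge, which is a foot of a crossing $c'$. Then $s(x)$ is the main ray of the right brick of $c'$ nearest to this foot.

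The map $s$ of the finite set of initial rays has a periodic orbit. We join the paths of this orbit into a closed curve $\gamma$.

At an edge ray of the orbit, the curve either crosses the edge along the two opposite rays or turns onto the edge. In the second case we round the corner.

At a main ray of the orbit, say of level $j$ at the crossing $c$, the curve arrives along a main ray, a side ray or an incoming edge. It leaves along the main ray of the right brick or along an outgoing edge. Both the arriving and the leaving segment are horizontal, with directions $\vartheta\in[-\frac\pi2,\frac\pi2]$ and heights $\psi=\vartheta-j\pi$, for the same $j$. Round the corner between their projections by a convex arc, if there is a corner, and lift the result by \eqref{eq:lift}. We call this Legendrian arc a {\it passage} of level $j$.

The orbit visits each initial ray at most once, so there is at most one passage of each level at a crossing. A passage of level $j$ lies in the slab $|\psi+j\pi|\le\frac\pi2$. It meets the boundary of the slab only along the side ray on which it arrives. Hence different passages are disjoint, and $\gamma$ is a Legendrian knot.

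\smallskip
{\it The knot $\gamma$ is a positive braid.} The arcs of $\gamma$ in a brick are disjoint. Each starts at the left end of the brick and ends at a larger value of $t$. So after a smooth isotopy $t$ increases along $\gamma$, and the projection of $\gamma$ has double points only near the crossings of $K$.

Near a crossing $c$ the passages lie one above another, and we can straighten them so that any two cross at most once. Every passage leaves through the right brick or along one of its two edges. The upper part of this brick tilts towards smaller $u$. Hence, of two passages, the higher one leaves with the smaller $u$. If they cross, the overpassing one descends across the other, and the crossing is positive.

\smallskip
{\it The twisting of $\gamma$ is non-negative.} Along a passage the contact framing is vertical. Consider the part of $\gamma$ between two consecutive passages. If it starts along an outgoing edge, this edge has no rays, and the framing stays vertical until the next passage.

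Otherwise it starts along a main ray of a right brick. On arcs in bricks the contact framing agrees with the framing given by the brick. So by \eqref{eq:quarter} it turns by $+\frac14$ and becomes horizontal. It stays horizontal when the curve crosses edges along edge rays. Finally it returns to the vertical in one of three ways:
\begin{itemize}
\item by a turn of $+\frac14$, on arrival through a left brick;
\item by a turn of $-\frac14$, on arrival through a side brick;
\item by a turn of $-\frac14$, along an edge after its last ray.
\end{itemize}
Each part therefore contributes $0$ or $\frac12$. If $\gamma$ has no passages at all, its framing is horizontal throughout. In every case $\tw(\gamma)\ge0$, contrary to Lemma~\ref{lem:twist}.
\end{proof}

\subsection{Ladders}

Suppose that all $D_c$ vanish. Then a brick has one main ray at each end and no side rays. The two main rays divide its boundary into two sides. We call a dividing arc a {\it rung} if it joins the two sides, and we call the brick a {\it ladder} if all its dividing arcs are rungs. In a ladder both main rays are lone, and the two sides have equally many edge rays. A sweep removes the first rung of the right brick and adds a last rung to the left brick, so it takes ladders to ladders.

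\begin{Prop}\label{prop:ladder}
If $L$ is not destabilizable, it has a standard form in which all $D_c=0$ and all bricks are ladders.
\end{Prop}

\begin{proof}
Choose a standard form minimizing $\sum D_c$, and convex bricks for it. Proposition~\ref{prop:key} gives a lone inner initial ray. Cases a) and b) of Lemma~\ref{lem:moves} are excluded, so a sweep is possible. The new standard form is again minimal, and we equip it with the bricks provided by that lemma. Repeating the argument gives an infinite sequence of sweeps.

Let $N_c$ be the number of sweeps of $c$ performed up to some moment. An edge $e$ from $c$ to $c'$, which originally had $k_e$ half turns, now has $k_e-N_c+N_{c'}$. Hence
$$N_{c'}\ge N_c-k_e .$$
The diagram is a connected directed graph with two edges entering and two leaving each vertex. So any crossing can be reached from any other along a directed path. Since $\sum N_c$ tends to infinity, every $N_c$ does. Only crossings with $D_c=0$ are swept, so all $D_c$ vanish.

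Suppose that the right brick of some crossing $c$ has a dividing arc which is not a rung. No sweep removes such an arc. Count the rungs of this brick which separate its left main ray from all such arcs. A sweep of $c$ requires this number to be positive and lowers it by one. A rung added at the right end of the brick is not counted, and sweeps in other columns do not change the dividing set. So $c$ can be swept only finitely many times, a contradiction.
\end{proof}

\subsection{Collecting the twisting}

Call an edge {\it closing} if it crosses the level $t=0$. There are $n$ closing edges.

\begin{Lem}\label{lem:collect}
In Proposition~\ref{prop:ladder} we can arrange that, for some $k\ge1$, all closing edges have $k_e=2k$ and all other edges have $k_e=0$. We can also arrange that the co-orientation of $\xi$ at the crossings agrees with that of the form \eqref{eq:model}.
\end{Lem}

\begin{proof}
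Lift the diagram to the infinite cyclic cover of the annulus. The two sides of each brick have the same number of edge rays, and the union of the lifted faces is simply connected. Hence there is an integer function $P$ on the lifted crossings with $k_e=P(c')-P(c)$ for every edge $e$ from $c$ to $c'$. The deck transformation adds a constant $\kappa\ge0$ to $P$. This constant is positive, since otherwise there would be no edge rays and no inner initial rays, contrary to Proposition~\ref{prop:key}.

As the bricks are ladders, a crossing can be swept whenever both of its outgoing edges have rays. The sweep adds $1$ to $P$ at all lifts of this crossing.

Consider the crossings with $0<t<1$. If $P$ is not constant on them, take the last crossing $c$ at which $P$ is minimal. An outgoing edge of $c$ ends either at a later crossing with $0<t<1$, where $P$ is larger, or in the next period, where $P\ge P(c)+\kappa$. So $c$ can be swept. This does not change the maximum of $P$ over $0<t<1$, and after finitely many steps $P$ is constant there.

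Now $k_e=\kappa$ on the closing edges and $k_e=0$ on the others. The crossings are connected to one another by edges without twisting, so the co-orientation of $\xi$ points towards the same side, $\p_u$ or $-\p_u$, at all of them. In particular $\kappa$ is even. If the side is the wrong one, sweep every crossing once, from the last to the first. This restores the numbers $k_e$ and reverses the side.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:ben}, a Legendrian link of the given type can be destabilized only finitely many times. So we may assume that $L$ is not destabilizable. Choose $f$ and $k$ as in Lemma~\ref{lem:collect}, and let $X\subset W$ be the union of the skeleton and the bricks.

We compare $f^*\xi$ with the model $W_k$. In $W_k$ the skeleton is Legendrian and has the same numbers $D_c$ and $k_e$. The position of the twisting along an edge is immaterial. A brick between two closing edges contains $2k$ Legendrian segments $\{v=0,\ \chi\equiv\frac\pi2\pmod \pi\}$, along which it is tangent to the contact structure. They cut it into disks with $tb=-1$. So the brick is a ladder when made convex relative to these segments. The other bricks have just two rays and are ladders as well.

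The two contact structures thus agree near $G$ after an isotopy, and have the same dividing sets on the bricks. By (C2) we may assume that $f$ is a co-orientation preserving contact embedding of a neighborhood $\mathcal O\subset W_k$ of $X$, with $f(K)=L$.

We now extend this embedding to a round tube. Let $\chi(t_0)=\frac\pi2$. Near $t=t_0$ the contact form is $\cos\chi\,du-\sin\chi\,dv$. Legendrian curves there are lifts of nearly horizontal fronts in the $(u,v)$-plane, and $X$ projects to the segment $[1,n]\times\{0\}$. Surround this segment by a very thin front with two cusps and no crossings. Its lift is a Legendrian unknot with $tb=-1$ in $\mathcal O$. It is a meridian on the boundary of a solid torus $V\subset\mathcal O$ which is a regular neighborhood of $X$.

Make $\p V$ convex, keeping this meridian. The dividing set meets the meridian twice and has no contractible components, so it consists of two longitudes. By (C4), $V$ is a standard neighborhood of a Legendrian core.

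This core has twisting $-k$. Indeed, its twisting is at most $-k$ because $V$ lies in a round tube $V_R=\{u^2+v^2\le R^2\}$, which is a standard neighborhood of $C_0$. It is at least $-k$ because $V$ contains a Legendrian core with that twisting: follow the edges along $u=1$, and at each crossing of the first column turn from one to the next by a passage close to the crossing arc.

By (C4) the layer between $\p V$ and $\p V_R$ is an invariant collar. It therefore embeds into an arbitrarily thin collar outside $\p V$. We obtain a contact embedding $V_R\to\mathcal O$ which is the identity on $V$. Composing it with $f$ gives a contact embedding $\tilde f:V_R\to M$ with $\tilde f(K)=L$. The knot $C=\tilde f(C_0)$ is a Legendrian representative of $J$ with $tb(C)=m_0-k$. The dilations of $W_k$ give a Legendrian isotopy from $L$ to $\Lambda(C,\beta)$.

Finally, $C$ is not destabilizable, by Lemma~\ref{lem:stab}. All changes of $f$ in the proof were isotopies, so the correspondence between components is preserved.
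\end{proof}

\section{Classification results}\label{sec:class}

\subsection{Closed positive braids}

\begin{proof}[Proof of Theorem~\ref{thm:braids}]
Apply Theorem~\ref{thm:main} with $J$ the unknot and $m_0=0$. By Theorem~\ref{thm:EF} we have $C=U$, so $L$ and $L'$ are stabilizations of $\Lambda(\beta)$.

Write $L=f(K)$, and obtain $f'$ with $L'=f'(K)$ by following $f$ with the given smooth isotopy. Matching components of $L$ and $L'$ are then stabilizations of the same component of $\Lambda(\beta)$. The numbers of positive and of negative stabilizations are determined by $tb$ and $r$, so they agree.
\end{proof}

\begin{Cor}\label{cor:two}
If two positive braids $\beta$ and $\beta'$ have smoothly isotopic non-split closures, then $\Lambda(\beta)$ and $\Lambda(\beta')$ are Legendrian isotopic.
\end{Cor}

\begin{proof}
By Theorem~\ref{thm:braids} each of the two links is a stabilization of the other. Comparing $tb$ shows that no stabilizations occur.
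\end{proof}

Thus every Legendrian isotopy invariant of $\Lambda(\beta)$ depends only on the smooth link type of the closure. This applies to its contact homology algebra and to its set of exact Lagrangian fillings up to Hamiltonian isotopy.

\begin{Cor}
Let a knot be the closure of a positive braid with $n$ strands and $w$ crossings. It has exactly one Legendrian representative for each pair $(tb,r)$ with
$$tb+|r|\le w-n,\qquad tb+r\equiv w-n\pmod 2,$$
and no others. Its transversal representatives in the standard $S^3$ are classified by the self-linking number.
\end{Cor}

\begin{proof}
These pairs are the invariants of the stabilizations of $\Lambda(\beta)$. The second statement follows from the first, because transversal knots correspond to Legendrian knots up to negative stabilization \cite{EFM,EH1}.
\end{proof}

\subsection{Satellites}

\begin{Cor}
Let $J$ be a knot in the standard $S^3$, let $m_0\ge2g(J)$, and suppose that $J(\beta,m_0)$ is a knot. Its maximal Thurston--Bennequin invariant is
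$$n\,\overline{tb}(J)+n(n-1)m_0+w .$$
If the Legendrian representatives of $J$ are classified by $tb$ and $r$, then so are those of $J(\beta,m_0)$.
\end{Cor}

\begin{proof}
The formula follows from Theorem~\ref{thm:main} and \eqref{eq:invts}.

By Theorem~\ref{thm:main} and Lemma~\ref{lem:stab}, every representative can be written as $S_+^aS_-^b\Lambda(C,\beta)$ with $0\le a,b<n$, where $C$ may now be stabilized. Put $A=n(n-1)m_0+w$. Then
$$tb+r=n\big(tb(C)+r(C)\big)+A-2b,\qquad tb-r=n\big(tb(C)-r(C)\big)+A-2a .$$
The numbers $tb(C)\pm r(C)$ are odd. So the left sides determine $a$ and $b$ by reduction modulo $2n$, and then they determine $tb(C)$ and $r(C)$. By hypothesis these determine $C$.
\end{proof}

\begin{Rem}
{\rm In the standard $S^3$ the genus in \eqref{eq:framing} can be replaced by the smooth slice genus. In Lemma~\ref{lem:twist}, and in the bound on $tb(C)$, one uses parallel copies of a slice surface and the slice-Bennequin inequality \cite{Ru}.

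For a companion which is not Legendrian simple, Theorem~\ref{thm:main} lists all representatives of the satellite. We do not decide here whether $\Lambda(C,\beta)$ determines $C$. For cables this is known \cite{CEM}.}
\end{Rem}

\begin{thebibliography}{FPST}

\bibitem[Be]{Be} D.~Bennequin, Entrelacements et \'equations de Pfaff, {\it Ast\'erisque} {\bf 107--108} (1983), 87--161.

\bibitem[BW]{BW} J.~Birman and R.~Williams, Knotted periodic orbits in dynamical systems I: Lorenz's equations, {\it Topology} {\bf 22} (1983), 47--82.

\bibitem[Ca]{Ca} R.~Casals, Lagrangian skeleta and plane curve singularities, {\it J. Fixed Point Theory Appl.} {\bf 24} (2022).

\bibitem[CN]{CN} R.~Casals and L.~Ng, Braid loops with infinite monodromy on the Legendrian contact DGA, {\it J. Topol.} {\bf 15} (2022), 1927--2016.

\bibitem[CEM]{CEM} A.~Chakraborty, J.~Etnyre and H.~Min, Cabling Legendrian and transverse knots, {\it J. Symplectic Geom.} {\bf 20} (2022).

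\bibitem[Ch]{Ch} Yu.~Chekanov, Differential algebra of Legendrian links, {\it Invent. Math.} {\bf 150} (2002), 441--483.

\bibitem[CGH]{CGH} V.~Colin, E.~Giroux and K.~Honda, Finitude homotopique et isotopique des structures de contact tendues, {\it Publ. Math. IH\'ES} {\bf 109} (2009), 245--293.

\bibitem[DET]{DET} J.~Dalton, J.~Etnyre and L.~Traynor, Legendrian torus and cable links, {\it J. Symplectic Geom.} {\bf 22} (2024).

\bibitem[DG]{DG} F.~Ding and H.~Geiges, Legendrian knots and links classified by classical invariants, {\it Commun. Contemp. Math.} {\bf 9} (2007), 135--162.

\bibitem[DP]{DP} I.~Dynnikov and M.~Prasolov, An algorithm for comparing Legendrian knots, preprint, 2023.

\bibitem[El]{El} Y.~Eliashberg, Contact 3-manifolds twenty years since J.~Martinet's work, {\it Ann. Inst. Fourier} {\bf 42} (1992), 165--192.

\bibitem[EF]{EF} Y.~Eliashberg and M.~Fraser, Topologically trivial Legendrian knots, {\it J. Symplectic Geom.} {\bf 7} (2009), 77--127.

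\bibitem[EFM]{EFM} J.~Epstein, D.~Fuchs and M.~Meyer, Chekanov--Eliashberg invariants and transverse approximations of Legendrian knots, {\it Pacific J. Math.} {\bf 201} (2001), 89--106.

\bibitem[EH1]{EH1} J.~Etnyre and K.~Honda, Knots and contact geometry I: torus knots and the figure eight knot, {\it J. Symplectic Geom.} {\bf 1} (2001), 63--120.

\bibitem[EH2]{EH2} J.~Etnyre and K.~Honda, Cabling and transverse simplicity, {\it Ann. of Math.} {\bf 162} (2005), 1305--1333.

\bibitem[EVH]{EVH} J.~Etnyre and J.~Van Horn-Morris, Fibered transverse links and the Bennequin bound, {\it Int. Math. Res. Not.} (2011), 1483--1509.

\bibitem[EVe]{EVe} J.~Etnyre and V.~V\'ertesi, Legendrian satellites, {\it Int. Math. Res. Not.} (2018), 7241--7304.

\bibitem[FM]{FM} E.~Fern\'andez and H.~Min, Spaces of Legendrian cables and Seifert fibered links, arXiv:2310.12385.

\bibitem[FPST]{FPST} S.~Fomin, P.~Pylyavskyy, E.~Shustin and D.~Thurston, Morsifications and mutations, {\it J. London Math. Soc.} {\bf 105} (2022), 2478--2554.

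\bibitem[GSW]{GSW} H.~Gao, L.~Shen and D.~Weng, Augmentations, fillings, and clusters, {\it Geom. Funct. Anal.} {\bf 34} (2024).

\bibitem[Gi]{Gi} E.~Giroux, Convexit\'e en topologie de contact, {\it Comment. Math. Helv.} {\bf 66} (1991), 637--677.

\bibitem[Ho]{Ho} K.~Honda, On the classification of tight contact structures I, {\it Geom. Topol.} {\bf 4} (2000), 309--368.

\bibitem[Me]{Me} W.~Menasco, Closed incompressible surfaces in alternating knot and link complements, {\it Topology} {\bf 23} (1984), 37--44.

\bibitem[Ru]{Ru} L.~Rudolph, Quasipositivity as an obstruction to sliceness, {\it Bull. Amer. Math. Soc.} {\bf 29} (1993), 51--59.

\end{thebibliography}

\end{document}
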